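\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathtools,geometry}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{question}[lemma]{Question}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\rmd}{\,\mathrm{d}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Finite Time Extinction of Passive Scalars by Sobolev Flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
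\maketitle

\begin{abstract}
We show that incompressible stirring in the DiPerna--Lions class can homogenize a diffusing scalar completely in finite time.
Given any dimension $d\ge2$, diffusivity $\kappa>0$, time $T>0$ and mean zero initial datum, we construct a divergence free velocity field for which the solution of the advection-diffusion equation vanishes identically at time $T$.
The field is smooth before time $T$, and belongs to $L^1([0,T];W^{1,p}(\T^d))$ for every $p<\infty$.
This disproves, for every finite $p$, the lower bounds on the energy conjectured by Drivas, Elgindi, Iyer and Jeong and by Bru\`e and Nguyen.
We also find the exact threshold.
Among fields with $|\nabla u(t)|_{L^p}\le a(t)\Theta(p)$ for all $p$, where $a$ is integrable and $\Theta$ is nondecreasing, extinction is possible if and only if $\int^\infty \mathrm{d}p/\Theta(p)<\infty$.
\end{abstract}

\section{Introduction}

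A passive scalar which diffuses while being stirred by a divergence free velocity field $u$ on the torus $\T^d$ evolves according to
\begin{equation}\label{e:ad}
  \partial_t\theta+u\cdot\nabla\theta=\kappa\Delta\theta\,,\qquad \theta(0)=\theta_0\,,
\end{equation}
where $\kappa>0$ is the diffusivity.
The mean of $\theta$ is conserved and we take it to be zero, so that $|\theta(t)|_{L^2}$ is the distance to the homogeneous state.
This distance decreases in time.
A basic problem is to determine how small a given amount of stirring can make it.

If stirring is measured in the Lipschitz norm, the distance never reaches zero.
An argument of Poon~\cite{Poon} (see~\cite{MD}) gives
\begin{equation}\label{e:poon}
  |\theta(t)|_{L^2}\ge|\theta_0|_{L^2}\exp\Big(-\kappa\frac{|\nabla\theta_0|_{L^2}^2}{|\theta_0|_{L^2}^2}\int_0^t\exp\Big(2\int_0^s|\nabla u|_{L^\infty}\rmd s'\Big)\rmd s\Big)\,.
\end{equation}
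Much of the Lipschitz theory of transport extends to Sobolev fields.
Solutions are unique and there is no anomalous dissipation~\cite{DL}, and for $p>1$ the mixing scale is at least exponentially small in the $L^1_tW^{1,p}_x$ norm of $u$~\cite{CDL}.
It was therefore expected that~\eqref{e:poon} extends as well, in the form
\begin{equation}\label{e:conj}
  |\theta(t)|_{L^2}\ge|\theta_0|_{L^2}\exp\Big(-r(\kappa)\,C_1(\theta_0)\int_0^t\exp\Big(C_2\int_0^s|\nabla u|_{L^p}\rmd s'\Big)\rmd s\Big)\,,
\end{equation}
with $r$, $C_1$, $C_2$ independent of $u$.
Drivas, Elgindi, Iyer and Jeong~\cite[\S1.3]{DEIJ} conjectured~\eqref{e:conj} for $p=1$ as a diffusive counterpart of Bressan's mixing conjecture, and noted that it was unknown for every $p\in(1,\infty)$.
Bru\`e and Nguyen~\cite{BN} conjectured it for smooth fields and every $p\in[1,\infty)$, with $r(\kappa)=|\log\kappa|^{-p}$.
We show that no bound of this kind holds, and we identify the regularity at which a lower bound is restored.

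\subsection{Main Results}

Given a nondecreasing function $\Theta\colon[1,\infty)\to[1,\infty)$, we use the Yudovich seminorm~\cite{Yud}
\[
  |u|_{Y^\Theta}=\sup_{1\le p<\infty}\frac{|\nabla u|_{L^p}}{\Theta(p)}\,.
\]
Our main result is that every scalar can be homogenized exactly, in any prescribed time.

\begin{theorem}[Finite time extinction]\label{t:main}
Let $d\ge2$, $\kappa>0$, $T>0$, and let $\theta_0\in L^2(\T^d)$ have mean zero.
There is a divergence free field
\[
  u\in C^\infty([0,T)\times\T^d)\cap\bigcap_{p<\infty}L^1([0,T];W^{1,p}(\T^d))
\]
for which the solution of~\eqref{e:ad} satisfies
\[
  \lim_{t\to T}|\theta(t)|_{L^2}=0\,.
\]
Moreover, $\int_0^T|u|_{Y^\Theta}\rmd t<\infty$ for every $\Theta$ such that $\int_1^\infty\mathrm{d}p/\Theta(p)<\infty$.
\end{theorem}

Thus~\eqref{e:ad} is not backward unique in the DiPerna--Lions class, although it is well posed forward in time.
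Multiplying $u$ by a cutoff in time which vanishes near $T$, and recalling that the energy decreases, we obtain a statement about smooth fields.

\begin{corollary}\label{c:conj}
Let $d,\kappa,T,\theta_0$ be as above, and let $1\le p<\infty$.
There is $A<\infty$ such that the infimum of $|\theta(T)|_{L^2}$, over divergence free $u\in C^\infty([0,T]\times\T^d)$ with $\int_0^T|\nabla u|_{L^p}\rmd t\le A$, is zero.
In particular, \eqref{e:conj} is false for every $d\ge2$, every $p<\infty$, every $\kappa>0$ and every mean zero $\theta_0\ne0$, whatever the values of $r$, $C_1$ and $C_2$.
\end{corollary}

The condition on $\Theta$ in Theorem~\ref{t:main} cannot be weakened.

\begin{theorem}[Lower bound under the Osgood condition]\label{t:lower}
Suppose that $\int_1^\infty\mathrm{d}p/\Theta(p)=\infty$.
For every $\theta_0\in L^2(\T^d)$ and $A<\infty$ there is $K=K(d,\Theta,\theta_0,A)$ with the following property.
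If $\kappa>0$, and $u\in L^1([0,T];W^{1,1}(\T^d))$ is divergence free with $\int_0^T|u|_{Y^\Theta}\rmd t\le A$, then
\[
  |\theta(t)|_{L^2}\ge\tfrac12\,e^{-\kappa K^2t}\,|\theta_0|_{L^2}\qquad\text{for all }t\in[0,T]\,.
\]
\end{theorem}

For example, extinction is impossible for $\Theta(p)=p$, which covers planar flows with bounded vorticity, and for $\Theta(p)=p\log(e+p)$.
It is possible for $\Theta(p)=p\log^2(e+p)$.
Our last result shows that smallness of the Sobolev norm does not restore backward uniqueness.

\begin{theorem}[Extinction by small fields]\label{t:small}
Let $d\ge2$ and $\theta_0=\cos(Nx_1)$, where $N$ is an integer that is large in terms of $d$.
Then the conclusion of Theorem~\ref{t:main} holds for some $T\le C\kappa^{-1}N^{-1/25}$, with a field satisfying
\[
  \int_0^T|\nabla u|_{L^p}\rmd t\le Cp\,N^{-1/(100p)}\qquad\text{for all }1\le p<\infty\,.
\]
\end{theorem}

\begin{remark}
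The field in Theorem~\ref{t:main} depends on $\theta_0$ and $\kappa$.
Dependence on $\kappa$ is unavoidable, since a fixed Sobolev field has no anomalous dissipation.
For the same reason, our results do not contradict bounds on the energy dissipated as $\kappa\to0$ at fixed time and fixed cost.
Any finite dimensional space of data can be extinguished by a single field, by treating one basis vector at a time on consecutive time intervals.
\end{remark}

\subsection{A Criterion for Changing the Low Modes at Negligible Cost}

We prove Theorem~\ref{t:main} by pushing the bottom of the Fourier spectrum of $\theta$ to infinity, in steps $N\to N+J$.
Each step uses a total strain of order $J/N$.
We apply this strain only in a strip of width about $N^{-1/100}$, which makes the $L^p$ norms summable.
The difficulty is the part of the scalar outside the strip.
It too must be moved to higher frequencies, and almost exactly, because a remainder left at a low frequency outlives everything else.

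Two ingredients overcome this.
The first says that any change in the scalar which is small \emph{relative to its local amplitude} can be produced exactly, on all low modes, by a flow that is very small in $C^1$.
The amplitude may vary over the torus by a factor which is much larger than any power of the frequency.
Below, $\bP_R$ is the projection onto the frequencies $|\xi|\le R$, and $f$ has \emph{degree at most $R$} if $\bP_Rf=f$.

\begin{proposition}\label{p:exchange}
Let $R$ be an integer that is large in terms of $d\ge 2$, and set $\eps=R^{-14d}$.
Let $\omega\colon\T^d\to(0,\infty)$ satisfy
\begin{equation}\label{e:weight}
  |\log\omega(x)-\log\omega(x')|\le\tfrac14\,(R|x-x'|)^{1/2}\,.
\end{equation}
Let $f$ be a real function of degree at most $R$, and let $F$ be a continuous real vector field, such that
\begin{equation}\label{e:hyp}
  |f|\le R\,\omega\,,\qquad |F|\le R^{-41d}\omega\,,\qquad \big|\{|\nabla f|<R^{-4d}\omega\}\big|\le R^{-d-1}\,.
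\end{equation}
Then there is a smooth, mean zero, divergence free field $v$, with $|\nabla v|_{L^\infty}\le R^{-1}$, whose time one map $\Phi$ satisfies
\[
  \bP_R(f\circ\Phi)=\bP_R\,e^{\eps^2\Delta}(f+\dv F)\,.
\]
\end{proposition}

This lets us insert a faint wave, wait until it dominates, and then delete the wave that preceded it.
The new wave has to decay more slowly than the old one, so it would seem that the frequency can only go down.
The second ingredient is that the comparison is local.
The function
\[
  e^{i(N+2J)y}\,(1-e^{iy})^{-2\Lambda J}\,,
\]
suitably smoothed at $y=0$, contains only frequencies $\ge N+2J$.
However, away from $y=0$ the derivative of its phase is $N+2J-\Lambda J$.
If $\Lambda$ is large, then for a short time this function decays more slowly than waves of frequency $N$, everywhere except in a thin strip.
Outside the strip it therefore takes over with no help from the flow.
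Inside the strip we pay for a shear.

\subsection{Connections with Mixing, Enhanced Dissipation and Backward Uniqueness}

For H\"older velocity fields, a fixed fraction of the energy can be dissipated as $\kappa\to0$~\cite{DEIJ,CCS,AV,EL}, and that fraction can be one~\cite{HCR}.
The role of the Osgood condition in this problem is studied in~\cite{LLT}.
These results concern the limit $\kappa\to0$, and the fields lie outside the DiPerna--Lions class.
For Sobolev fields the dissipation in that limit obeys logarithmic bounds~\cite{BN,Seis}.
Bou-Rabee and Cooperman~\cite{BC} recently disproved Bressan's conjecture by mixing superexponentially fast in the $L^1_tW^{1,1}_x$ cost.
Such inviscid mixing cannot reach scale zero at finite cost~\cite{HS}, and it is not available when $p>1$~\cite{CDL}.
Theorem~\ref{t:main} relies on diffusion in an essential way.

The closest earlier work is that of Rowan~\cite{Rowan}.
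At fixed $\kappa$ he constructed solutions that decay double exponentially with $u$ bounded on $\T^2$, like $e^{-ct^2}$ with $u$ Lipschitz on $\T^3$, and superexponentially with $u$ smooth on $\T^4$.
See also~\cite{KX} for bounded drifts.
None of these solutions vanishes in finite time.
We follow~\cite{Rowan} in passing from one Fourier mode to the next, and in using the fact that a move to a lower frequency is cheap.

Switching off a wave where another one dominates is the method behind the counterexamples of Pli\'s~\cite{Plis}, Miller~\cite{Miller} and Meshkov~\cite{Mesh}, in which one varies the leading coefficients or a complex potential.
Del Santo and Prizzi~\cite{DSP} found an Osgood threshold for backward uniqueness in terms of the time regularity of the leading coefficients.
Our proof of Proposition~\ref{p:exchange} imitates a variable diffusivity by rapid oscillations, as in Taylor dispersion, using the decomposition into rank one matrices familiar from convex integration~\cite{Nash,DS}.

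\subsection{Notation Convention and Plan of this Paper}

We take $\T^d=(\R/2\pi\Z)^d$ with normalized measure.
The letter $C$ denotes constants that depend only on $d$, unless we say otherwise.
We fix a smooth, radial, nonincreasing function $\chi$ on $\R^d$, equal to $1$ for $|\xi|\le1$ and to $0$ for $|\xi|\ge2$.
We choose it in the Gevrey class of order $3/2$, so that $\hat\chi$ and $\nabla\hat\chi$ are $O(e^{-|z|^{1/2}})$.
All our velocity fields lie in $L^1_tH^1_x$.
For such fields, \eqref{e:ad} has a unique weakly continuous solution in $L^\infty_tL^2_x$, by the commutator argument of~\cite{DL}.

Proposition~\ref{p:exchange} is proved in \S\ref{s:exchange}.
In \S\ref{s:construction} we build the velocity field and prove Theorems~\ref{t:main} and~\ref{t:small}.
Theorem~\ref{t:lower} is proved in \S\ref{s:lower}, and \S\ref{s:disc} lists two open questions.

\section{Changing the Low Modes}\label{s:exchange}

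\begin{proof}[Proof of Proposition~\ref{p:exchange}]
Write $\|g\|=\sup|g|/\omega$ and $S=\chi(D/R)$.
The kernel of $S$ on $\T^d$ is bounded by $CR^d\exp(-\frac12(R|z|)^{1/2})$.
The same holds for the kernel of $R^{-1}\nabla\chi(D/2R)$, the gradient being taken in $x$.
By~\eqref{e:weight} we therefore have, for every measurable set $Z$,
\begin{equation}\label{e:W}
  \|Sg\|\le C\|g\|\,,\qquad \|S(1_Zg)\|\le CR^d|Z|\,\|g\|\,,\qquad \|\nabla g\|\le CR\|g\|\ \text{ if $g$ has degree at most }2R\,.
\end{equation}
In particular, $\|\nabla f\|\le CR^2$ and $\|\nabla^2f\|\le CR^3$.
Let $Z=\{|\nabla f|<R^{-4d}\omega\}$ and $\mu=R^{-40d}=R^{-12d}\eps^2$.
Let $X$ be the set of real vector fields $H$ of degree at most $2R$ with $\|H\|\le\mu$.
This is a compact convex subset of a finite dimensional space.
We associate a velocity field to each $H\in X$, and then choose $H$ by a fixed point argument.
\medskip

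\emph{An effective diffusivity:}
Set $B_0=0$ on $Z$.
Off $Z$, let $\nu=\nabla f/|\nabla f|$ and
\[
  B_0=\frac{H\otimes\nu+\nu\otimes H-(H\cdot\nu)\,\nu\otimes\nu}{|\nabla f|}\,.
\]
Then $B_0$ is symmetric, $B_0\nabla f=H-1_ZH$, and $|B_0|\le3R^{4d}\mu$.
Let $B=\bP_{2R}B_0$.
We have
\begin{equation}\label{e:B}
  |B|_{L^\infty}\le CR^{d/2}|B_0|_{L^2}\le R^{-7d}\eps^2\,,\qquad \bP_R(B\nabla f)=\bP_R(H-1_ZH)\,,
\end{equation}
where the identity holds because $f$ has degree at most $R$.
\medskip

\emph{The velocity field:}
Let $\{e_j\}$ consist of the standard basis vectors $\mathbf e_a$ and the vectors $\mathbf e_a\pm\mathbf e_b$ with $a<b$.
The matrices $e_j\otimes e_j$ span the symmetric matrices, and their sum is $(2d-1)I$.
Write $B=\sum_j\beta_j\,e_j\otimes e_j$, with each $\beta_j$ a fixed linear function of $B$.
Fix $q_j\in\Z^d\setminus\{0\}$ with $q_j\cdot e_j=0$, and $q_i\ne\pm q_j$ for $i\ne j$.
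Put
\[
  \sigma=\frac{\eps}{\sqrt{2d-1}}\,,\qquad L=10R\,,\qquad b_j=2\sigma+\frac{\beta_j}{\sigma}\,,\qquad \psi_j=b_j\sin(Lq_j\cdot x)\,,
\]
and define
\[
  v=\sum_j\frac{(q_j\cdot\nabla\psi_j)\,e_j-(e_j\cdot\nabla\psi_j)\,q_j}{L|q_j|^2}=\sum_j\Big(b_j\cos(Lq_j\cdot x)\,e_j+r_j\sin(Lq_j\cdot x)\Big)\,.
\]
This field is divergence free and has mean zero.
The vectors $r_j$ have degree at most $2R$, and $|r_j|\le CL^{-1}|\nabla b_j|_{L^\infty}\le CR^{-7d}\eps$.
Hence $|v|\le C\eps$ and $|\nabla v|\le CR\eps\le R^{-1}$.
Since $b_j^2/4=\sigma^2+\beta_j+\beta_j^2/(4\sigma^2)$, we obtain
\[
  \tfrac12\,v\otimes v=\eps^2I+B+B_1+B_2\,,\qquad B_1=\frac14\sum_j\Big(\frac{\beta_j^2}{\sigma^2}\,e_j\otimes e_j+r_j\otimes r_j\Big)\,,
\]
where $B_2$ contains only frequencies $|\xi|\ge6R$.
Note that $|B_1|\le CR^{-14d}\eps^2$.
\medskip

\emph{The action on low modes:}
Let $\Phi_s$ be the flow of $v$, and $\Phi=\Phi_1$.
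The operator $v\cdot\nabla=\dv(v\,\cdot)$ commutes with composition with $\Phi_s$.
Taylor's formula thus gives
\[
  f\circ\Phi=f+v\cdot\nabla f+\dv\big(\tfrac12(v\otimes v)\nabla f\big)+\dv V\,,\qquad V=v\int_0^1\frac{(1-s)^2}{2}\,\big((v\cdot\nabla)^2f\big)\circ\Phi_s\rmd s\,.
\]
The projection $\bP_R$ annihilates $v\cdot\nabla f$ and $B_2\nabla f$.
Using~\eqref{e:B}, we find
\begin{equation}\label{e:low}
  \bP_R(f\circ\Phi)=f+\eps^2\Delta f+\bP_R\dv\big(H-1_ZH+B_1\nabla f+V\big)\,.
\end{equation}
On the other hand,
\begin{equation}\label{e:target}
  \bP_Re^{\eps^2\Delta}(f+\dv F)=f+\eps^2\Delta f+\bP_R\dv F_1\,,\qquad F_1=e^{\eps^2\Delta}SF+\sum_{n\ge2}\frac{\eps^{2n}}{n!}\Delta^{n-1}\nabla f\,.
\end{equation}

\emph{The fixed point:}
The flow moves points by at most $C\eps$, so $\omega\circ\Phi_s\le2\omega$ for $0\le s\le1$.
By~\eqref{e:W} and~\eqref{e:hyp},
\[
  \|S(1_ZH)\|\le CR^{-1}\mu\,,\quad \|B_1\nabla f\|\le CR^{2-14d}\eps^2\,,\quad \|V\|\le CR^3\eps^3\,,\quad \|F_1\|\le CR^{-41d}+CR^4\eps^4\,.
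\]
As $d\ge2$, all four quantities are at most $CR^{-1}\mu$.
For large $R$, the continuous map
\[
  H\mapsto S\big(1_ZH-B_1\nabla f-V+F_1\big)
\]
therefore sends $X$ into itself.
It has a fixed point by Brouwer's theorem.
Since $\bP_RS=\bP_R$, the right sides of~\eqref{e:low} and~\eqref{e:target} agree at that point.
\end{proof}

\section{Construction of the Example}\label{s:construction}

Replacing $\theta(t)$ and $u(t)$ by $\theta(t/\kappa)$ and $\kappa^{-1}u(t/\kappa)$ preserves all $L^1_t$ norms of the velocity.
We may thus assume that $\kappa=1$.
For a large integer $N$, set
\begin{equation}\label{e:param}
  M=\lfloor N^{1/100}\rfloor\,,\qquad J=M^5\,,\qquad R=N^2\,,\qquad \tau=\frac{M}{2NJ}\,,\qquad \tau_0=\frac MN\,,\qquad \eps=R^{-14d}\,.
\end{equation}
The symbol $o(\cdot)$ refers to the limit $N\to\infty$, and is uniform in $x$.
We call a mean zero function $f$ \emph{$N$-prepared} if, for some $\gamma>0$,
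\[
  f=\gamma\,(\cos Nx_1+r)\,,\qquad |r|_{L^2}<R^{-50d}\,,\qquad |(1-\bP_R)r|_{L^2}<e^{-N^2}\,.
\]
This is an open condition on mean zero functions in $L^2$.
The construction consists of repeating the following cycle.

\begin{proposition}\label{p:cycle}
Let $N$ be large in terms of $d$, and set $T_N=2\tau_0+2\tau-4\eps^2\le3M/N$.
For every $N$-prepared $f$ there is a smooth, mean zero, divergence free field $u$, compactly supported in time in $(0,T_N)$, with the following properties.
The solution of~\eqref{e:ad} with datum $f$ is $(N+J)$-prepared at time $T_N$, and $|\theta(T_N)|_{L^2}\le\frac12|f|_{L^2}$.
Moreover, there is a function $\alpha(t)$ such that
\begin{equation}\label{e:cost}
  |\nabla u(t)|_{L^p}\le\alpha(t)\,M^{-1/p}\quad\text{for all }1\le p<\infty\,,\qquad \int_0^{T_N}\alpha\rmd t\le C\,\frac JN\,.
\end{equation}
\end{proposition}

We will alternate the heat flow with compositions with volume preserving maps.
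The latter are realized by fast flows, as follows.
Let $\Phi$ be the time one map of a smooth divergence free field $v$.
Fix $0\le\varphi\in C_c^\infty((0,1))$ with integral one, and set
\begin{equation}\label{e:fast}
  u(t)=-\eta^{-1}\varphi(t/\eta)\,v\,,\qquad 0\le t\le\eta\,.
\end{equation}
In the variable $s=t/\eta$, equation~\eqref{e:ad} becomes $\partial_s\theta-\varphi\,v\cdot\nabla\theta=\eta\Delta\theta$.
Hence $\theta(\eta)\to\theta_0\circ\Phi$ in $L^2$ as $\eta\to0$.
For smooth $\theta_0$ this follows from the energy estimate for the difference, and it extends to $L^2$ because the solution operators are contractions.
The time integral of any spatial norm of $u$ equals that norm of $v$.

\subsection{Bounds on Waves}

An \emph{envelope} is a trigonometric polynomial $G(x_2)$ of degree at most $M^2$, such that
\[
  \sum_q|q|^m|\hat G(q)|\le CJM^m\log M\,,\qquad m=0,1,2\,.
\]
On the complex strip $|\im y|\le2M^{-2}$ we then have $|G^{(m)}(y)|\le CJM^m\log M$ for $m=0,1,2$.
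Let $\cH_t=e^{t(\Delta+N^2)}$.
The next lemma says that a wave decays at the rate given by its local frequency.

\begin{lemma}\label{l:wave}
Let $G$ and $\psi$ be envelopes, and let $k=(k_1,k_2,0,\dots,0)\in\Z^d$ satisfy $||k|-N|\le4J$.
Let $t_1,t_2\ge0$, and suppose that $t=t_1+t_2$ satisfies $t\le2\tau_0$ and $|k_2|t\le M/J$.
Then
\[
  w=\cH_{t_2}\big(e^{\psi}\,\cH_{t_1}e^{ik\cdot x+G}\big)
\]
has the form $e^{ik\cdot x}W(x_2)$, and
\begin{gather}
  \log|w|=\re(G+\psi)-2N(|k|-N)\,t-2k_2\im\big(tG'+t_2\psi'\big)+o(1)\,,\label{e:wave}\\
  |(1-\bP_R)w|_{C^1}\le e^{-N^{7/4}}\,.\label{e:tail}
\end{gather}
\end{lemma}

\begin{proof}
Let $h$ be entire and periodic, and let $X$ be a centered Gaussian variable of variance $2s$.
Checking on Fourier modes, we see that
\[
  e^{s\Delta}\big(e^{ik\cdot x}h(x_2)\big)=e^{ik\cdot x-|k|^2s}\,\mathbf E\,h(x_2+2ik_2s+X)\,.
\]
Consequently, with independent centered Gaussians $X_1$, $X_2$ of variances $2t_1$, $2t_2$,
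\[
  W(y)=e^{(N^2-|k|^2)t}\,\mathbf E\exp\big(G(y+2ik_2t+X_1+X_2)+\psi(y+2ik_2t_2+X_2)\big)\,.
\]
The imaginary shifts are at most $2M/J\le M^{-2}$.
Dropping $X_1$ and $X_2$ changes the exponent by at most $M^7(|X_1|+|X_2|)$.
Since $M^7\sqrt{\tau_0}\to0$, this changes the expectation by a factor $1+o(1)$.
Next, expand $G$ and $\psi$ to first order in the imaginary shifts.
The error is at most $C(M/J)^2JM^2\log M=o(1)$.
Finally, $(|k|^2-N^2)t=2N(|k|-N)t+O(J^2\tau_0)$, and $J^2\tau_0\to0$.
This proves~\eqref{e:wave}.

The same formula gives $|W(y)|\le e^{CM^6}$ for $|\im y|\le M^{-2}$.
Thus $|\hat W(q)|\le\exp(CM^6-|q|M^{-2})$.
Only $|q|\ge R/2$ contribute to $(1-\bP_R)w$, and~\eqref{e:tail} follows.
\end{proof}

We now choose the waves and the shear.
Fix $0\le\varrho\in C_c^\infty((-1,1))$ with $\int_\R\varrho=2\pi$.
Fix an odd function $z\in C_c^\infty((-2,2))$ with $z'=14$ on $[-1,1]$, and let $\Lambda=7+\frac12|z'|_{L^\infty}$.
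For $y\in[-\pi,\pi]$ put
\[
  \varrho_M(y)=M\varrho(My)\,,\qquad z_M(y)=M^{-1}z(My)\,,
\]
and extend these functions periodically.
Note that $\varrho_M$ has mean one.
For every $m$ we have $|\hat\varrho_M(q)|+M^2|\hat z_M(q)|\le C_m(1+|q|/M)^{-m}$.
Define
\[
  G(y)=2\Lambda J\sum_{1\le q\le M^2}\frac{\hat\varrho_M(q)}{q}\,e^{iqy}\,,\qquad E=\re G\,,\qquad \zeta=\frac JN\,\bP_{M^2}z_M\,.
\]
Then $G$, $E$ and $iN\zeta$ are envelopes, $|E|=o(M^6)$, and
\begin{equation}\label{e:profiles}
  \im G'=\Lambda J(\varrho_M-1)+O(M^{-10})\,,\qquad \zeta'=\frac JN\big(z_M'+O(M^{-10})\big)\,.
\end{equation}
The shear is $\Psi(x)=(x_1+\zeta(x_2),x_2,\dots,x_d)$.
It is the time one map of $\zeta(x_2)\mathbf e_1$, and it multiplies a wave $e^{ik\cdot x}W(x_2)$ by $e^{ik_1\zeta}$.
By~\eqref{e:profiles},
\begin{equation}\label{e:shearcost}
  |\zeta'|_{L^p}\le C\,\frac JN\,M^{-1/p}\qquad\text{for all }1\le p<\infty\,.
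\end{equation}

Let $n=\lfloor(N-3J)/\sqrt2\rfloor$, and let $c_3$, $c_4$ be complex numbers of modulus one, to be chosen later.
With $E$ and $G$ regarded as functions of $x_2$, set
\begin{align*}
  w_1&=e^{i(N-J)x_1+E}\,, & w_2&=e^{in(x_1+x_2)+E}\,,\\
  w_3&=c_3\,e^{i(N+2J)x_1+E}\,, & w_4&=c_4\,e^{ix_1+i(N+2J)x_2+G}\,.
\end{align*}
Since $G$ has only positive frequencies, $w_3$ and $w_4$ contain only frequencies $|\xi|\ge N+2J$.

Observe that $2NJ\tau=M$, $2NJ\tau_0=2M^6$, $\sqrt2\,n=N-3J+O(1)$ and $2n^2\tau J/N=M/2+o(1)$.
Lemma~\ref{l:wave} and~\eqref{e:profiles} then give the moduli of the following six waves:
\begin{equation}\label{e:table}
\begin{aligned}
  a&=e^{-2M^6}\cH_{\tau_0}w_1\,, &\qquad \log|a|&=E+o(1)\,,\\
  \tilde a&=e^{-2M}(\cH_\tau a)\circ\Psi\,, & \log|\tilde a|&=E-M+o(1)\,,\\
  b&=e^{-3M}(\cH_\tau w_2)\circ\Psi\,, & \log|b|&=E+o(1)\,,\\
  \tilde b&=\cH_\tau b\,, & \log|\tilde b|&=E+M\big(3-\tfrac12z_M'\big)+o(1)\,,\\
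  h_3&=e^{-M}\cH_\tau w_3\,, & \log|h_3|&=E-3M+o(1)\,,\\
  h_4&=e^{-M}\cH_\tau w_4\,, & \log|h_4|&=E+M\big(\Lambda-3-\Lambda\varrho_M\big)+o(1)\,.
\end{aligned}
\end{equation}
All six satisfy~\eqref{e:tail}.
Define
\[
  \omega_*=\exp\big(E+M\max\{-3,\ \Lambda-3-\Lambda\varrho_M\}\big)\,.
\]
The key point is that $\tilde b$ is dominated \emph{everywhere} by one of the high frequency waves $h_3$, $h_4$:
\begin{equation}\label{e:key}
  \max\{|h_3|,|h_4|\}=e^{o(1)}\omega_*\,,\qquad |\tilde b|\le2e^{-M}\omega_*\,.
\end{equation}
Indeed, in the strip $|x_2|\le1/M$ we have $3-\frac12z_M'=-4$.
Outside it we have $\varrho_M=0$ and $3-\frac12z_M'\le\Lambda-4$.

\subsection{One Cycle}

\begin{proof}[Proof of Proposition~\ref{p:cycle}]
By linearity, assume that $f=\cos Nx_1+r$.
The cycle has four steps.
In step $i$ we exchange a function $f_i$ for a function $g_i$, using Proposition~\ref{p:exchange} with a weight $\omega_i$, and then let the heat flow act.
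The shear is applied between the second and third steps.
The functions, weights and times are
\[
\begin{array}{c|l|l|c|c}
  i & f_i & g_i & \omega_i & t_i\\ \hline
  \rule{0pt}{13pt}1 & \cos Nx_1+\bP_Rr & \cos Nx_1+e^{-M^6}\re w_1 & 1 & \tau_0\\
  2 & \re a+e^{-M^6}\cos Nx_1 & \re(a+e^{-M}w_2) & e^E & \tau\\
  3 & \re(b+\tilde a) & \re(b+e^{-M}w_3+e^{-M}w_4) & e^E & \tau\\
  4 & \re(h_3+h_4+\tilde b) & \re(h_3+h_4)+e^{-M^6}\cos(N+J)x_1 & \omega_* & \tau_0
\end{array}
\]

\emph{The exchanges are allowed:}
We check the hypotheses of Proposition~\ref{p:exchange} for $\bP_Rf_i$.
Each $\log\omega_i$ is bounded by $o(M^6)$ and has Lipschitz constant at most $M^7$.
Its increment over a distance $\ell$ is thus at most $\min\{M^6,M^7\ell\}\le(M^{13}\ell)^{1/2}$, which gives~\eqref{e:weight}.
By~\eqref{e:tail}, $f_i-\bP_Rf_i$ is $O(e^{-N^{7/4}})$ in $C^1$, which is negligible compared to $R^{-4d}\omega_i$.
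By~\eqref{e:table} and~\eqref{e:key}, $|\bP_Rf_i|\le C\omega_i$.

Every wave $w$ above has a single nonzero frequency $k_1$ in $x_1$, so that $\re w=\partial_1\re(w/ik_1)$.
Each wave that is added or removed in step $i$ has modulus at most $2e^{-M}\omega_i$.
In the first step we also remove $\bP_Rr=\dv\nabla\Delta^{-1}\bP_Rr$, and
\[
  |\nabla\Delta^{-1}\bP_Rr|+|\nabla\bP_Rr|\le CR^{d/2+1-50d}\,.
\]
Hence $g_i=f_i+\dv F_i$ with $|F_i|\le R^{-41d}\omega_i$.

It remains to bound the set $Z_i=\{|\nabla\bP_Rf_i|<R^{-4d}\omega_i\}$.
For $i=1,2,3$, let $w$ be $e^{iNx_1}$, $a$, $b$ respectively.
Then $|w|\ge\omega_i/2$ and $|\partial_1(\bP_Rf_i-\re w)|\le R^{-4d}\omega_i$.
On each line parallel to the $x_1$ axis, $\omega_i$ is constant and $\partial_1\re w$ is a sinusoid of amplitude at least $\omega_i/2$.
Thus $|Z_i|\le CR^{-4d}$.

For $i=4$, we similarly have $Z_4\subset\{|\partial_1\re(h_3+h_4)|<2R^{-4d}\omega_*\}$.
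Let $c_3$ and $c_4$ be independent and uniform on the unit circle, and fix $x$.
One of $|h_3(x)|$, $|h_4(x)|$ is at least $\omega_*(x)/2$.
Condition on the phase of the other.
Then $\partial_1\re(h_3+h_4)(x)=\rho\cos\vartheta+\rho'$, where $\vartheta$ is uniform, $\rho'$ is a constant, and $\rho\ge\omega_*(x)/2$.
So $x\in Z_4$ with probability at most $CR^{-2d}$.
By Fubini's theorem we can fix $c_3$, $c_4$ so that $|Z_4|\le CR^{-2d}\le R^{-d-1}$.

Proposition~\ref{p:exchange} now provides fields $v_i$ with $|\nabla v_i|_{L^\infty}\le R^{-1}$, whose time one maps satisfy
\[
  \bP_R\big((\bP_Rf_i)\circ\Phi_i\big)=\bP_Re^{\eps^2\Delta}g_i\,.
\]
Let $U_i\phi=e^{(t_i-\eps^2)\Delta}(\phi\circ\Phi_i)$.
The heat flow in $U_i$ damps the modes $|\xi|>R$ by a factor of at least $e^{R^2\tau/2}\ge e^{N^2}$.
Together with~\eqref{e:tail}, this gives
\begin{equation}\label{e:step}
  |U_if_i-e^{t_i\Delta}g_i|_{L^2}\le Ce^{-N^{7/4}}\,.
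\end{equation}

\emph{The steps fit together:}
By the definitions in~\eqref{e:table},
\[
  \cH_{\tau_0}g_1=e^{M^6}f_2\,,\qquad (\cH_\tau g_2)\circ\Psi=e^{2M}f_3\,,\qquad \cH_\tau g_3=f_4\,.
\]
The waves $h_3$, $h_4$ have size $e^{o(M^6)}$ and contain only frequencies $|\xi|\ge N+2J$.
Since $((N+2J)^2-(N+J)^2)\tau_0\ge2M^6$, we get
\[
  \cH_{\tau_0}g_4=e^{-3M^6+o(1)}\big(\cos(N+J)x_1+r'\big)\,,\qquad |r'|_{L^2}\le e^{-M^6/2}\,.
\]
Now recall that $e^{t\Delta}=e^{-N^2t}\cH_t$, with $N^2\tau_0=NM$ and $N^2\tau=N/(2M^4)$.
So each step produces the input of the next one, multiplied by a number less than one.
The product $\lambda$ of the four multipliers lies in $[e^{-3NM},e^{-NM}]$.
The operators $U_i$ and composition with $\Psi$ are contractions on $L^2$, and $|f-f_1|_{L^2}<e^{-N^2}$.
By~\eqref{e:step}, the function
\[
  f^+=U_4U_3\big((U_2U_1f)\circ\Psi\big)
\]
therefore differs from $\lambda(\cos(N+J)x_1+r')$ by at most $Ce^{-N^{7/4}}$ in $L^2$.
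Thus
\[
  f^+=\lambda\big(\cos(N+J)x_1+r^+\big)\,,\qquad |r^+|_{L^2}\le2e^{-M^6/2}\,.
\]
The heat flow in $U_4$ also gives $|(1-\bP_R)r^+|_{L^2}\le\lambda^{-1}e^{-R^2\tau_0/2}<e^{-(N+J)^2}$.
So $f^+$ is $(N+J)$-prepared, and $|f^+|_{L^2}\le\frac14|f|_{L^2}$.
\medskip

\emph{The velocity field:}
Realize each of the five maps $\Phi_1,\Phi_2,\Psi,\Phi_3,\Phi_4$ by a fast flow~\eqref{e:fast} of duration $\eta$.
Shorten the following period of heat flow accordingly, so that the total duration is exactly $T_N$.
As $\eta\to0$, the solution at time $T_N$ tends to $f^+$ in $L^2$.
For small $\eta$ it is therefore $(N+J)$-prepared, and its norm is at most $\frac12|f|_{L^2}$.
Finally, \eqref{e:cost} follows from~\eqref{e:shearcost} and the inequality $R^{-1}\le(J/N)M^{-1}$.
\end{proof}

\subsection{Proof of Theorem~\ref{t:small}}\label{s:iterate}

We prove the statement for any $N$-prepared datum, of which $\cos Nx_1$ is an example.
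Let $N_0=N$ and $N_{j+1}=N_j+J_j$, where $M_j$, $J_j$ are given by~\eqref{e:param} at $N_j$.
Apply Proposition~\ref{p:cycle} with $N_0,N_1,\dots$ on consecutive time intervals.
For the indices $j$ with $2^m\le N_j<2^{m+1}$ we have
\[
  \sum_j\frac{J_j}{N_j}\le2\,,\qquad M_j\ge\tfrac12\,2^{m/100}\,.
\]
Since $T_{N_j}\le3(J_j/N_j)M_j^{-4}$, the total duration
\[
  T^*(N)=\sum_jT_{N_j}
\]
is at most $CN^{-1/25}$.
Note that it does not depend on the datum.
The resulting field is smooth on $[0,T^*(N))$.
The norm of $\theta$ is nonincreasing and is at least halved in every cycle, so it tends to zero as $t\to T^*(N)$.

By~\eqref{e:cost},
\[
  \int_0^{T^*(N)}|\nabla u|_{L^p}\rmd t\le C\sum_{2^{m+1}>N}2^{-m/(100p)}\le Cp\,N^{-1/(100p)}\,.
\]
As $u$ has mean zero, it belongs to $L^1_tW^{1,p}_x$.
Splitting the range of $p$ into the intervals $[2^i,2^{i+1})$, we also get
\begin{align*}
  \int_0^{T^*(N)}|u|_{Y^\Theta}\rmd t
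  &\le C\sum_{m\ge0}\sup_{p\ge1}\frac{2^{-m/(100p)}}{\Theta(p)}
  \le C\sum_{i\ge0}\frac1{\Theta(2^i)}\sum_{m\ge0}2^{-m/(200\cdot2^i)}\\
  &\le C\sum_{i\ge0}\frac{2^i}{\Theta(2^i)}
  \le C\Big(1+\int_1^\infty\frac{\mathrm{d}p}{\Theta(p)}\Big)\,.
\end{align*}
This completes the proof.\hfill\qedsymbol

\subsection{Proof of Theorem~\ref{t:main}}

It remains to prepare an arbitrary datum.
We use a classical approximation property of volume preserving maps (see for instance~\cite{BG}), and include the argument for completeness.

\begin{lemma}\label{l:rearr}
Let $f,g\in L^2(\T^d)$ have the same distribution, where $d\ge2$, and let $\delta>0$.
There is a finite composition $\Phi$ of time one maps of smooth divergence free fields, such that $|f\circ\Phi-g|_{L^2}<\delta$.
\end{lemma}

\begin{proof}
Approximate $f$ and $g$ within $\delta/5$ by functions $f'$, $g'$ that are constant on the cubes of a fine grid.
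Monotone rearrangement is a contraction in $L^2$, so some permutation of the cubes takes $f'$ to within $2\delta/5$ of $g'$.
Every permutation is a product of transpositions of adjacent cubes.
It thus suffices to swap two adjacent cubes, fixing the others, up to a set of arbitrarily small measure.

The union of the two cubes is the product of a planar rectangle, which we center at the origin, with a $(d-2)$-dimensional cube.
Let $\rho$ be the Minkowski functional of a smooth, centrally symmetric convex body that fills most of the rectangle.
The field $\nabla^\perp\rho^2$ is odd and homogeneous of degree one.
So all its orbits have the same period, and its flow at half the period is $x\mapsto-x$.
Multiply this field by a cutoff in $\rho$ supported in $(0,1)$, and by a cutoff in the other $d-2$ coordinates.
The result is smooth and divergence free, and a multiple of it performs the required swap.
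\end{proof}

We may assume that $\theta_0\ne0$.
Let $\theta^*$ be the even function on $\T$ which is nonincreasing on $[0,\pi]$ and has the same distribution as $\theta_0$.
It has mean zero and is not constant, so $\int\theta^*(y)\cos y\rmd y>0$.
For every integer $N\ge1$, the function $g_N(x)=\theta^*(Nx_1)$ also has the distribution of $\theta_0$, and
\[
  e^{t\Delta}g_N=\gamma\,(\cos Nx_1+r)\,,\qquad |r|_{L^2}\le C(\theta_0)\,e^{-3N^2t}\,,\qquad |(1-\bP_R)r|_{L^2}\le C(\theta_0)\,e^{-(N^4-N^2)t}\,,
\]
with $\gamma>0$.
Choose $N$ so large that $T^*(N)\le T/2$, and that $e^{t\Delta}g_N$ is $N$-prepared at $t=T-T^*(N)\ge T/2$.

By Lemma~\ref{l:rearr} and~\eqref{e:fast}, a smooth field brings $\theta_0$ arbitrarily close to $g_N$ in an arbitrarily short time.
We then set $u=0$ until time $T-T^*(N)$.
Since being $N$-prepared is an open condition, we can arrange that $\theta(T-T^*(N))$ is $N$-prepared.
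On the remaining interval we use the field of \S\ref{s:iterate}.\hfill\qedsymbol

\section{Lower Bounds under the Osgood Condition}\label{s:lower}

To prove Theorem~\ref{t:lower} we replace the quotient $|\nabla\theta|_{L^2}^2/|\theta|_{L^2}^2$, on which~\eqref{e:poon} is based, by the fraction of the energy that lies at low frequencies.
Diffusion can only increase this fraction.
Transport barely changes it, provided the frequency cutoff is spread over enough scales.

For $j\ge0$ let $S_j=\chi(2^{-j}D)$.
Write $f_0=S_0f$ and $f_i=(S_i-S_{i-1})f$ for $i\ge1$.
Define
\[
  \ell_j=\inf_{p\ge2d}2^{dj/p}\,\Theta(p)\,.
\]
Then $\ell_j\le\ell_{j+1}\le\sqrt2\,\ell_j$, and $\ell_j\le2^d\Theta(j)$ for $j\ge2d$.
The hypothesis of Theorem~\ref{t:lower} thus gives $\sum_j1/\ell_j=\infty$.
By Bernstein's inequality,
\begin{equation}\label{e:bern}
  |\nabla S_ju|_{L^\infty}\le C\ell_j|u|_{Y^\Theta}\,,\qquad |(S_{j+1}-S_j)u|_{L^\infty}\le C2^{-j}\ell_j|u|_{Y^\Theta}\,.
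\end{equation}

\begin{lemma}\label{l:comm}
If $u$ is smooth and divergence free, and $f$ is smooth and real, then
\[
  \sum_{j\ge0}\frac{|\langle u\cdot\nabla f,S_jf\rangle|}{\ell_j}\le C_0\,|u|_{Y^\Theta}|f|_{L^2}^2\,,
\]
where $C_0$ depends only on $d$.
\end{lemma}

\begin{proof}
Normalize $|u|_{Y^\Theta}=1$.
The commutator $Q_j=[S_j,u\cdot\nabla]$ is symmetric, and $\langle Q_jf,f\rangle=2\langle u\cdot\nabla f,S_jf\rangle$.
Consider
\[
  \langle Q_jf_i,f_l\rangle=\langle u\cdot\nabla f_i,S_jf_l\rangle-\langle u\cdot\nabla S_jf_i,f_l\rangle\,,\qquad i\le l\,.
\]
This vanishes if $l\le j-1$ or $i\ge j+2$.
So assume that $i\le j+1$ and $l\ge j$.

If $l\ge i+3$, only the frequencies of $u$ between $2^{l-2}$ and $2^{l+2}$ contribute.
By~\eqref{e:bern}, both terms are then at most
\[
  C2^{i-l}\ell_l\,|f_i|_{L^2}|f_l|_{L^2}\le C\ell_j\,2^{i-j}\,2^{-(l-j)/2}\,|f_i|_{L^2}|f_l|_{L^2}\,.
\]
If $l\le i+2$, then $j-2\le i\le l\le j+3$, and we may replace $u$ by $v=S_{j+5}u$.
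Writing $S_j$ as a convolution gives $|[S_j,v\cdot\nabla]f_i|_{L^2}\le C2^{-j}|\nabla v|_{L^\infty}|\nabla f_i|_{L^2}\le C\ell_j|f_i|_{L^2}$.

Summing over $i$ and $l$, we obtain
\[
  |\langle Q_jf,f\rangle|\le C\ell_j\Big(\sum_i2^{-|i-j|/2}|f_i|_{L^2}\Big)^2\,.
\]
Now sum over $j$ and use Young's inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:lower}]
Assume that $\theta_0\ne0$ and, for now, that $u$ is smooth.
Choose $j_0$ with $|\bP_{2^{j_0}}\theta_0|_{L^2}^2\ge\frac34|\theta_0|_{L^2}^2$.
Then choose $j_1\ge j_0$ so large that
\[
  \eta=\Big(\sum_{j=j_0}^{j_1}\frac1{\ell_j}\Big)^{-1}\qquad\text{satisfies}\qquad 8C_0\eta A\le1\,.
\]
Let $K=2^{j_1+1}$ and $m=\eta\sum_{j=j_0}^{j_1}\ell_j^{-1}S_j$.
The symbol $m(\xi)$ is radial and nonincreasing.
It equals $1$ for $|\xi|\le2^{j_0}$ and $0$ for $|\xi|\ge K$.
By Lemma~\ref{l:comm},
\[
  |\langle u\cdot\nabla\theta,m\theta\rangle|\le C_0\eta\,|u|_{Y^\Theta}|\theta|_{L^2}^2\,.
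\]

As long as $\theta\ne0$, set $\mathcal E=\langle m\theta,\theta\rangle$, $q=\mathcal E/|\theta|_{L^2}^2$ and $\pi_\xi=|\hat\theta(\xi)|^2/|\theta|_{L^2}^2$.
Then
\[
  q'=-\kappa\sum_{\xi,\xi'}\big(m(\xi)-m(\xi')\big)\big(|\xi|^2-|\xi'|^2\big)\pi_\xi\pi_{\xi'}-\frac{2\langle u\cdot\nabla\theta,m\theta\rangle}{|\theta|_{L^2}^2}\ge-2C_0\eta\,|u|_{Y^\Theta}\,,
\]
because $m$ is nonincreasing in $|\xi|$.
Since $q(0)\ge\frac34$, it follows that $q\ge\frac12$.
Consequently,
\[
  \mathcal E'\ge-2\kappa K^2\mathcal E-2C_0\eta\,|u|_{Y^\Theta}|\theta|_{L^2}^2\ge-\big(2\kappa K^2+4C_0\eta\,|u|_{Y^\Theta}\big)\mathcal E\,.
\]
Hence $\theta$ does not vanish on $[0,T]$, and
\[
  |\bP_K\theta(t)|_{L^2}^2\ge\mathcal E(t)\ge\tfrac34\,e^{-1/2}e^{-2\kappa K^2t}|\theta_0|_{L^2}^2\ge\tfrac14\,e^{-2\kappa K^2t}|\theta_0|_{L^2}^2\,.
\]

For general $u$, mollify in space and time.
This does not increase $\int|u|_{Y^\Theta}\rmd t$, and the corresponding solutions converge to $\theta(t)$ weakly in $L^2$ for every $t$.
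Since $\bP_K$ has finite rank, the last inequality passes to the limit.
\end{proof}

\section{Discussion: Universality and Time Integrability}\label{s:disc}

Theorems~\ref{t:main} and~\ref{t:lower} determine the spatial regularity, in the Yudovich scale, at which a single solution can be extinguished.
The mechanism concentrates that solution in a thin strip, and all initial data cannot be concentrated there at once.
A weaker form of~\eqref{e:conj}, for the norm of the solution operator, is therefore not excluded by our results.

\begin{question}
Fix $\kappa>0$ and $1\le p<\infty$.
Is there a divergence free $u\in L^1([0,T];W^{1,p}(\T^d))$ for which \emph{every} bounded mean zero solution of~\eqref{e:ad} vanishes at time $T$?
\end{question}

Our fields act in short bursts, and we have only estimated them in $L^1$ in time, which is the norm appearing in~\eqref{e:conj}.
Some restriction on time integrability is necessary.
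The quotient $|\nabla\theta|_{L^2}^2/|\theta|_{L^2}^2$ grows by a factor of at most $\exp(\frac1{2\kappa}\int|u|_{L^\infty}^2\rmd t)$ (see~\cite{MD}).
So extinction is impossible in $L^2_tL^\infty_x$, and hence in $L^2_tW^{1,p}_x$ for $p>d$.

\begin{question}
For which $q>1$ and $p<\infty$ is finite time extinction possible with $u\in L^q([0,T];W^{1,p}(\T^d))$?
\end{question}

\end{document}
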